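\documentclass[12pt]{article}
\usepackage[total={6.5in,8.5in}]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{definition}[thm]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\divv}{div}
\DeclareMathOperator{\sech}{sech}

\title{A universal bound for chemotaxis with buoyancy\\ in two dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Coupling the Patlak-Keller-Segel equation to Darcy's law by a buoyancy force of strength $g\neq0$ is known to prevent blowup in a periodic channel, and in bounded planar domains with connected horizontal cross-sections. We prove that it does so in every smooth bounded planar domain, and also on the torus and on the whole plane, where the potential energy gives no finite budget. In all these settings the density satisfies $\|\rho(t)\|_{L^\infty}\le C(1+g^{-2}+t^{-1})$, where $C$ depends only on the mass and the domain. For mass above $8\pi$, the term $g^{-2}$ cannot be improved. The proof shows that a dense cluster has to lose mass as it sinks.
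\end{abstract}

\section{Introduction}

Transport by an incompressible flow does not smooth a function, yet it can decide whether a nonlinear parabolic equation stays regular. A standard testing ground for this effect is the Patlak-Keller-Segel equation
\[
\p_t\rho-\Delta\rho+\divv(\rho\nabla c)=0,\qquad -\Delta c=\rho-\rho_M,
\]
for a population $\rho$ attracted by a chemical $c$ of its own making. In two dimensions, a concentration of mass larger than $8\pi$ can collapse to a point in finite time \cite{JL,Nag,BDP}.

A prescribed flow can prevent the collapse if its amplitude is large compared with the data. This is known for mixing flows \cite{KX}, shear flows \cite{BH} and cellular flows \cite{IXZ}. For viscous flows driven by the population itself, there are analogous results when buoyancy is sufficiently strong \cite{HK,Hu}. On the plane, the Keller-Segel-Navier-Stokes system studied in \cite{WWZ} is globally regular up to the mass $8\pi$.

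Here we study the coupling to Darcy's law:
\begin{equation}\label{sys}
\begin{cases}
\p_t\rho+u\cdot\nabla\rho-\Delta\rho+\divv(\rho\nabla c)=0,\qquad -\Delta c=\rho-\rho_M,\\
u+\nabla p=-g\rho e_2,\qquad \divv u=0,\\
\p_\nu\rho=\p_\nu c=u\cdot\nu=0\ \text{ on }\p\Omega,\qquad \rho(\cdot,0)=\rho_0\ge0 .
\end{cases}
\end{equation}
The vector $\nu$ is the outer normal and $\rho_M$ is the mean of $\rho$. On $\R^2$ we set $\rho_M=0$ and $\nabla c=-\frac{x}{2\pi|x|^2}*\rho$, and require $u\in L^2$. We write $\T=\R/2\pi\mathbb Z$.

Hu, Kiselev and Yao \cite{HKY} discovered that in the channel $\T\times(0,\pi)$ all smooth solutions of \eqref{sys} are global, however small $g\ne0$ is. They showed that growth of $\|\rho\|_{L^2}$ consumes the potential energy $\int\rho x_2$, of which only a finite amount is available. The bound that can be read off from their argument depends on the datum and is doubly exponential in $1/|g|$. Kiselev and Sarsam \cite{KS} extended global regularity to smooth bounded planar domains under geometric hypotheses, the main one being that horizontal cross-sections are connected. This excludes, for example, an annulus or a U-shaped vessel. Neither work covers $\R^2$ or $\T^2$, where the population can sink forever.

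Our main result covers all of these domains and gives a bound that depends on the datum only through its mass.

\begin{thm}\label{main}
Let $\Omega$ be a bounded planar domain with smooth boundary, the channel $\T\times(0,\pi)$, the torus $\T^2$, or the plane $\R^2$. For every $M>0$ there is $C=C(M,\Omega)$ with the following property. If $g\neq0$ and $\rho_0\in L^1\cap L^\infty(\Omega)$ is nonnegative with $\int\rho_0\le M$, then the solution of \eqref{sys} is global, is smooth for $t>0$, and satisfies
\begin{equation}\label{bound}
\|\rho(t)\|_{L^\infty}\le C\Big(1+\frac1{g^2}+\frac1t\Big)\qquad\text{for all }t>0 .
\end{equation}
For $\Omega=\R^2$ the term $1$ can be omitted.
\end{thm}

The dependence on $g$ is optimal.

\begin{thm}\label{sharp}
Let $\Omega$ be as above and $M>8\pi$. If \eqref{bound} holds with $g^{-2}$ replaced by some function $\beta(g)\geq0$, with a constant $C(M,\Omega)$, then $\liminf_{g\to0}g^2\beta(g)>0$.
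\end{thm}

\begin{rmk}
1. The data used for Theorem \ref{sharp} depend on $g$. We do not claim that a fixed datum reaches the level $g^{-2}$, nor that the dependence on $M$ or $t$ is optimal.\\[0.1cm]
2. The analogue of Theorem \ref{main} fails on $\T^3$. A density independent of the vertical variable generates the velocity $-g\rho e_3$, which does not move it. It therefore solves the two-dimensional equation without flow, and may blow up \cite[Theorem 8.1]{KX}. Bounded three-dimensional domains remain open.
\end{rmk}

The heuristic picture is as follows. A cluster of diameter $r\ll |g|$ sinks with speed of order $|g|/r^2$, and drags along only the fluid within distance about $r$. Whatever diffuses out of this region is left behind. The cluster should therefore lose a definite amount of mass in each time interval of length $r^2$. The resource that runs out is mass, which is finite in every domain.

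To make this rigorous we follow the dense part of $\rho$ backward in time with a solution $h$ of the adjoint equation. A logarithmic estimate makes the set $\{h\approx1\}$ small. Darcy's law prevents $\rho$ from concentrating on that set, so a definite part of the mass lies where $h$ is bounded away from $1$. It follows that, a little earlier, strictly more mass lay above a somewhat lower density level (Proposition \ref{leak}). This step can be repeated only a bounded number of times.

Several tools are borrowed. The dissipation of potential energy, which we localize in height, comes from \cite{KY,HKY}. Proposition \ref{strat} is a weighted relative of the Nash-type inequalities of \cite{HKY,KS}, with a different, local proof. The quantity $\int(\rho-\lambda)_+$ appears in \cite{JL}, and the logarithmic estimate goes back to Nash and Moser \cite{Nash,Mo}. Duality was used for regularity with rough drifts in \cite{KN}. On the torus we use a two-point functional in the spirit of Glimm's interaction potential \cite{Gl}. The proof of Theorem \ref{sharp} perturbs the second moment argument of \cite{Nag}.

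\section{Preliminaries}
\subsection{Notation and conventions}

We assume $M\geq1$ and, after a reflection, $g>0$. Set
\[
\ell=\min(g,1),\qquad m(\lambda,t)=\int_\Omega(\rho(x,t)-\lambda)_+\,dx .
\]
Constants $C$ depend only on $M$ and $\Omega$, and $C_\eps$ may also depend on $\eps$. They never depend on $g$, or on the parameters $B,\tau,\kappa$ introduced below. Once a time interval $J$ is fixed, $\iint$ means $\int_J\int_\Omega$.

We write $\D(z,r)$ for a disc and $d(x)$ for the distance to $\p\Omega$, with $d=\infty$ if there is no boundary. Fix $r_0\in(0,1]$ such that $\p\Omega$ has a smooth tubular collar of width $2r_0$. We shall use the Nash and Ladyzhenskaya inequalities
\begin{equation}\label{NL}
\|\phi\|_{L^2}^2\le C(\Omega)\|\phi\|_{L^1}\|\phi\|_{H^1},\qquad
\|\phi\|_{L^4}^2\le C(\Omega)\|\phi\|_{L^2}\|\phi\|_{H^1}.
\end{equation}

For $R>0$ let $w_R(s)=\sech(s/R)$. When $\Omega=\T^2$ we take $R\le1$ and let $w_R$ denote the $2\pi$-periodization of this function. In both cases
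\[
0<w_R\le C,\qquad \int w_R=\pi R,\qquad |w_R'|\le w_R/R,\qquad |w_R''|\le w_R/R^2 .
\]

\subsection{The drift}

Let $\psi$ solve $-\Delta\psi=\p_1\rho$ with $\psi=0$ on $\p\Omega$; on $\R^2$ and $\T^2$, take $\psi=\p_1c$. With $\nabla^\perp=(-\p_2,\p_1)$, the Hodge decomposition gives $u=g\nabla^\perp\psi+gv$. Here $v$ is the $L^2$ projection of $-\rho e_2$ onto the divergence-free, curl-free fields tangent to $\p\Omega$. These form a finite-dimensional space of smooth fields, trivial on $\R^2$, so $\|v\|_{L^\infty}\le C$. The density solves
\[
\p_t\rho+\divv(b\rho)=\Delta\rho,\qquad b=g\nabla^\perp\psi+b_0,\qquad b_0=\nabla c+gv,
\]
where $\divv b=\rho_M-\rho$ and $b\cdot\nu=0$. The classical estimate $|\nabla G(x,y)|\le C/|x-y|$ for the Dirichlet and Neumann Green functions gives
\begin{equation}\label{green}
|\nabla c|+|\psi|\le C\,I\rho,\qquad I\rho(x):=\int_\Omega\frac{\rho(y)}{|x-y|}\,dy\le C\|\rho\|_{L^\infty}^{1/2}.
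\end{equation}
In the periodic settings, $|x-y|$ is the geodesic distance.

\section{Local well-posedness and conditional regularity}

The local theory is standard. The fixed point argument of \cite[Theorem 3.1]{HKY} uses only heat semigroup bounds, elliptic estimates for $c$, and the $L^q$ boundedness of $\rho\mapsto u$ for $1<q<\infty$. It applies in $L^1\cap L^\infty$ on each of our domains. It gives a unique mild solution on a maximal interval $[0,T_*)$, which is nonnegative, conserves mass, and is bounded on $[0,T]$ for $T<T_*$. For $t>0$ the solution is smooth, and its derivatives are bounded and integrable. If $T_*<\infty$, then $\|\rho(t)\|_{L^\infty}$ is unbounded as $t\nearrow T_*$.

On an interval $J=[t_0,t_1]\subset(0,T_*)$ we consider the adjoint problem
\begin{equation}\label{adj}
\p_th+b\cdot\nabla h+\Delta h=0,\qquad \p_\nu h=0 .
\end{equation}
The terminal value $h(t_1)\ge0$ will be smooth, satisfy the boundary condition, and have compact support if $\Omega=\R^2$. The maximum principle holds for \eqref{adj}, and $\int\rho h$ is constant in time. For smooth $F$ with $F(0)=0$ and a weight $W=W(x)$, integration by parts gives
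\begin{equation}\label{Fh}
-\frac{d}{dt}\int F(h)W+\int F''(h)|\nabla h|^2W
=\int F(h)(\rho-\rho_M)W-\int\big(\nabla F(h)+F(h)b\big)\cdot\nabla W .
\end{equation}

Our first use of $h$ shows that a large maximum requires a definite mass at a comparable level.

\begin{lem}\label{small}
There is $C_0=C_0(\Omega)$ such that the following holds. If $A\ge1$ and $\rho\le A$ during $[t-1/A,t]\subset(0,T_*)$, then for all $\lambda>0$,
\[
\|\rho(t)\|_{L^\infty}\le e\lambda+C_0A\,m(\lambda,t-1/A)^{1/2}.
\]
\end{lem}
\begin{proof}
Solve \eqref{adj} with $0\le h(t)\in C_c^\infty(\Omega)$ and $\int h(t)=1$. By \eqref{Fh}, $\|h\|_{L^1}\le e$ on the interval. By \eqref{Fh} and \eqref{NL}, the function $y(s)=\|h(t-s)\|_{L^2}^2$ satisfies $y'\le-y^2/C(\Omega)+3Ay$. Hence $y(1/A)\le C_0^2A$. Evaluating $\int\rho h$ at time $t-1/A$, we get
\[
\int\rho(t)h(t)\le e\lambda+\|(\rho-\lambda)_+\|_{L^2}\|h\|_{L^2}\le e\lambda+\big(A\,m(\lambda,t-1/A)\big)^{1/2}C_0A^{1/2}.
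\]
Now take the supremum over $h(t)$.
\end{proof}

\section{Energy estimates}

We work on short intervals on which the density is bounded.

\begin{definition}
Let $B\ge1$. An interval $J=[t_0,t_1]\subset(0,T_*)$ of length $\tau$ is \emph{$B$-admissible} if
\[
\rho\le B/\tau\ \text{ on }\Omega\times J,\qquad\text{and}\qquad B^3\tau\le\ell^2 .
\]
\end{definition}

The parameter $B$ will be chosen at the very end, so it is essential that no constant depends on it.

\begin{lem}\label{darcy}
On a $B$-admissible interval, $\|b_0\|_{L^\infty}\le Cg/\tau$. Moreover, if $R\ge\ell/B$ and $w=w_R(x_2-z)$ for some $z$, then
\begin{equation}\label{wd}
\int|\nabla\psi|^2w\le-\int\rho\,\p_1\psi\,w+\frac C\tau .
\end{equation}
\end{lem}
\begin{proof}
By \eqref{green}, $\tau\|b_0\|_{L^\infty}\le C(\sqrt{B\tau}+g\tau)\le Cg$. Testing $-\Delta\psi=\p_1\rho$ with $\psi w$ gives
\[
\int|\nabla\psi|^2w=-\int\rho\,\p_1\psi\,w+\frac12\int\psi^2w''.
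\]
Integrating first in $x_1$, we see that $\int|x-y|^{-3/2}w\,dx\le C\int|x_2-y_2|^{-1/2}w\,dx_2\le CR^{1/2}$. Minkowski's inequality then gives $\int(I\rho)^{3/2}w\le CR^{1/2}$. By \eqref{green},
\[
\int\psi^2|w''|\le CR^{-2}(B/\tau)^{1/4}R^{1/2}=C\tau^{-1}B^{1/4}(\tau/R^2)^{3/4}\le C/\tau,
\]
because $\tau/R^2\le1/B$.
\end{proof}

In the rest of this section $\Omega\ne\T^2$ and $w=\sech(x_2/g-n)$ with $n\in\mathbb Z$. The next inequality holds at each fixed time. It uses only the local geometry of $\p\Omega$, which is why horizontal cross-sections play no role in Theorem \ref{main}.

\begin{prop}\label{strat}
For $\eps\in(0,1)$ and $\lambda\ge\ell^{-2}$,
\[
\int\rho^{3/2}w\le C\eps\int\frac{|\nabla\rho|^2}{(\rho+\lambda)^{3/2}}\,w+\frac{C_\eps}{\sqrt\lambda}\int|\nabla\psi|^2w+C_\eps\sqrt\lambda\int\rho w .
\]
\end{prop}
\begin{proof}
Put $k=8M/\eps$ and $\mu_0=k^4r_0^{-2}\lambda$. For $\mu\ge\mu_0$ let
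\[
s=\sqrt{\eps/\mu},\qquad \xi=\min\big(1,(\rho/\mu-1)_+\big).
\]
Then $k^2s\le r_0\ell$. In particular $8s\le r_0$, and $w$ changes by a bounded factor over heights of order $s$. We claim that
\begin{equation}\label{level}
\mu\int\xi^2w\le C\eps\int|\nabla\xi|^2w+\frac{C_\eps}\mu\int|\nabla\psi|^2w .
\end{equation}
Integration along normal segments of length $8s$ gives
\[
\int\xi^2w\le C\int_{\{d\ge4s\}}\xi^2w+Cs^2\int|\nabla\xi|^2w .
\]
Cover $\{d\ge4s\}$, with bounded overlap, by axis-parallel squares $Q$ of side $s$ that meet this set. If $\int_Q\rho\le\eps/2=\mu|Q|/2$, then $\xi$ vanishes on at least half of $Q$. For such squares the Poincar\'e inequality gives $\mu\int_Q\xi^2w\le C\eps\int_Q|\nabla\xi|^2w$.

There are at most $C/\eps$ other squares. Let $Q$ be one of them, and move the origin to a point of $Q$ where $d\ge4s$. There is a disc $\D(z,r_0)\subset\Omega$ with $|z|\le r_0-4s$. We may suppose $z_1\ge0$, the other case being symmetric. For $0\le\sigma\le ks$,
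\[
|\sigma e_1-z|^2\le(r_0-4s)^2+k^2s^2\le(r_0-3s)^2 .
\]
So $\Omega$ contains the rectangle $\mathcal R=[-s,(k+1)s]\times[-2s,2s]$.

Let $\varphi=\alpha_1(x_1)\alpha_2(x_2)$ in $\mathcal R$ and $\varphi=0$ elsewhere, where both factors are piecewise linear. The factor $\alpha_1$ takes the values $0,1,0$ at $-s,s,(k+1)s$. The factor $\alpha_2$ equals $1$ on $[-s,s]$ and vanishes at $\pm2s$. Then $\p_1\varphi\ge\frac1{2s}\mathbf 1_Q-\frac1{ks}$ and $\|\nabla\varphi\|_{L^2}\le C\sqrt k$. Therefore
\[
\frac{\eps}{8s}=\frac{\eps}{4s}-\frac M{ks}\le\int\rho\,\p_1\varphi=-\int\nabla\psi\cdot\nabla\varphi\le C\sqrt k\,\|\nabla\psi\|_{L^2(\mathcal R)} .
\]
Thus $\mu\le C_\eps\int_{\mathcal R}|\nabla\psi|^2$, and
\[
\mu\int_Q\xi^2w\le\eps\sup_Qw\le \frac{C_\eps}{\mu}\int|\nabla\psi|^2w .
\]
Summing over the squares proves \eqref{level}. Multiplying it by $\sqrt\mu$, we obtain
\[
\int_{\{2\mu<\rho\le4\mu\}}\rho^{3/2}w\le C\eps\int_{\{\mu<\rho<2\mu\}}\frac{|\nabla\rho|^2}{(\rho+\lambda)^{3/2}}\,w+\frac{C_\eps}{\sqrt\mu}\int|\nabla\psi|^2w .
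\]
Sum over $\mu=2^j\mu_0$, $j\ge0$, and use $\rho^{3/2}\le\sqrt{2\mu_0}\,\rho$ where $\rho\le2\mu_0$.
\end{proof}

We now bound the activity in a layer of height $g$ in terms of the time that the mass spends there.

\begin{prop}\label{local}
Let $J$ be $B$-admissible, and set
\[
\Theta=\iint\rho w,\qquad E=\iint|\nabla\psi|^2w,\qquad X=\iint\rho^{3/2}w .
\]
Then $E\le C$ and $X\le C\sqrt\Theta$.
\end{prop}
\begin{proof}
All three quantities are finite, and $\Theta\le M\tau\le M\ell^2$. We may assume $\Theta>0$.

\medskip\noindent\textbf{Step 1: dissipation.}
Choose a smooth $\hat d$ that equals $d$ near $\p\Omega$ and satisfies $0\le\hat d\le\ell$, $|\nabla\hat d|\le C$ and $|\Delta\hat d|\le C/\ell$. On $\R^2$ take $\hat d=0$. The weight $W=(1+2\hat d/g)w$ obeys
\[
w\le W\le3w,\qquad|\nabla W|\le Cw/g,\qquad|\Delta W|\le Cw/\ell^2,\qquad-\p_\nu W\ge w/g\ \text{ on }\p\Omega .
\]
For $\lambda>0$ let $N=N(\rho)=\sqrt{\rho+\lambda}-\sqrt\lambda$. The equation for $\rho$ gives
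\begin{align*}
\frac14\int\frac{|\nabla\rho|^2}{(\rho+\lambda)^{3/2}}W-\int_{\p\Omega}N\p_\nu W
={}&\frac d{dt}\int NW-\int N(\Delta W+b\cdot\nabla W)\\
&+\int(N-\rho N')(\rho-\rho_M)W .
\end{align*}
We have $0\le N-\rho N'\le N\le\min(\sqrt\rho,\rho/\sqrt\lambda)$. Integrate over $J$. The time derivative contributes at most $C/\sqrt\lambda$. By Lemma \ref{darcy}, so do the terms containing $\Delta W$ and $b_0$. The term containing $g\nabla^\perp\psi$ is at most $C\sqrt{\Theta E}$, and the last term is at most $3X$. Hence
\begin{equation}\label{diss}
\iint\frac{|\nabla\rho|^2}{(\rho+\lambda)^{3/2}}\,w+\frac1g\int_J\int_{\p\Omega}Nw\le C\Big(\frac1{\sqrt\lambda}+X+\sqrt{\Theta E}\Big).
\end{equation}
Integrate Proposition \ref{strat} over $J$, insert \eqref{diss}, and fix $\eps$ small enough to absorb $X$. The choice $\lambda=M(1+E)/\Theta\ge\ell^{-2}$ yields
\begin{equation}\label{XE}
X\le C\sqrt{\Theta(1+E)} .
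\end{equation}

\noindent\textbf{Step 2: potential energy.}
Let $\Phi(x_2)=\int_{-\infty}^{x_2/g-n}\sech s\,ds$, so that $0<\Phi<\pi$ and $\Phi'=w/g$. Then
\[
\frac d{dt}\int\rho\Phi=\int\rho\,\p_1\psi\,w+\frac1g\int\rho\,(b_0\cdot e_2)\,w-\frac1g\int\p_2\rho\,w .
\]
Lemma \ref{darcy} with $R=g$ gives $E\le C+g^{-1}\big|\iint\p_2\rho\,w\big|$.

Now take $\lambda=\ell^{-2}$ and write $\rho=(\rho-\lambda)_++\min(\rho,\lambda)$. Apply the Cauchy-Schwarz inequality to the first part. In the second part, integrate by parts and use $\min(\rho,\lambda)\le3\sqrt\lambda\,N$. This gives
\[
\frac1g\Big|\iint\p_2\rho\,w\Big|\le\frac C\ell\Big(X\iint\frac{|\nabla\rho|^2}{(\rho+\lambda)^{3/2}}\,w\Big)^{1/2}+\frac3{\ell g}\int_J\int_{\p\Omega}Nw+\frac\Theta{g^2}.
\]
By \eqref{diss}, \eqref{XE} and $\Theta\le M\ell^2$, we conclude that
\[
E\le C+\frac C\ell\big(\ell+X+\sqrt{\Theta E}\big)\le C+C\sqrt{1+E}.
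\]
So $E\le C$, and \eqref{XE} gives the bound on $X$.
\end{proof}

\section{Main estimates}

The aim of this section is the following statement, valid in all of our domains.

\begin{prop}\label{key}
Let $0<\kappa\le1/3$ and $\Gamma=\log(1+1/\kappa)$. Let $J=[t_0,t_1]$ be $B$-admissible with $B\ge\Gamma$. Suppose that $h$ solves \eqref{adj} on $J$, with $0\le h(t_1)\le1$ and $\int h(t_1)\le2M\tau$. Then
\[
\iint_{\{h>1-\kappa\}}\rho\le C\,\Gamma^{-1/3}\tau .
\]
\end{prop}

\subsection{The logarithmic estimate}

Let $F$ be convex and increasing on $[0,1]$ with $F(0)=0$, so that $0\le F(h)\le F(1)h$. By \eqref{Fh} with $W=1$, both $\sup_J\int F(h)$ and $\iint F''(h)|\nabla h|^2$ are at most $3MF(1)\tau$. We use this for $F(h)=h$, for $F(h)=h^2$, and for
\[
F(h)=\log\frac{1+\kappa}{1+\kappa-h},\qquad\text{which has }F''=(F')^2\text{ and }F(1)=\Gamma .
\]
With this last choice put $f=F(h)/\Gamma$. Then $0\le f\le h\le 1$. Also $f\ge1/2$ on the space-time set $S=\{h>1-\kappa\}$, since $F(1-\kappa)=\Gamma-\log2\ge\Gamma/2$. For every $R\ge\ell/B$ we have $\tau/R^2\le1/B\le1/\Gamma$, and therefore
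\begin{equation}\label{hest}
\sup_J\int h\le3M\tau,\qquad
\iint\Big(|\nabla h|^2+\frac{h^2}{R^2}\Big)\le C\tau,\qquad
\iint\Big(|\nabla f|^2+\frac{f^2}{R^2}\Big)\le\frac{C\tau}\Gamma .
\end{equation}

We shall partition $\Omega$ into horizontal layers $\Omega_n$ of equal height. Let $\Omega_n^*$ be the union of $\Omega_n$ and its two neighbors. Let $\chi_n(x_2)\in[0,1]$ be a smooth cutoff that equals $1$ on $\Omega_n$, is supported in $\Omega_n^*$, and has derivative bounded by $C$ divided by the height.

\subsection{Bounded domains, the channel and the plane}

\begin{proof}[Proof of Proposition \ref{key} for $\Omega\ne\T^2$]
Take $\Omega_n=\Omega\cap\{n\le x_2/g<n+1\}$, and set
\[
\Sigma=\sum_n\,\sup_{J}\int_{\Omega_n}h^2 .
\]
Suppose $0\le\phi\le h$. Apply the second inequality of \eqref{NL} to $\chi_n\phi$, and then the Cauchy-Schwarz inequality in $n$. We obtain
\begin{equation}\label{L4}
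\sum_n\|\phi\|^2_{L^4(\Omega_n\times J)}\le C\,\Sigma^{1/2}\Big(\iint|\nabla\phi|^2+\ell^{-2}\phi^2\Big)^{1/2}.
\end{equation}
Next, use \eqref{Fh} with $F(h)=h^2$ and $W=\chi_n$, take the supremum in time, and sum over $n$. By \eqref{hest} and Lemma \ref{darcy},
\[
\Sigma\le C\tau+C\iint\Big(\frac{h|\nabla h|}\ell+\frac{h^2|b_0|}g+h^2|\nabla\psi|\Big)\le C\tau+C\iint h^2|\nabla\psi| .
\]
In particular $\Sigma$ is finite. Proposition \ref{local} gives $\|\nabla\psi\|_{L^2(\Omega_n\times J)}\le C$ for every $n$. By \eqref{L4} and \eqref{hest}, the last integral is then at most $C\sqrt{\Sigma\tau}$. Hence $\Sigma\le C\tau$.

Let $S_n=S\cap(\Omega_n\times J)$. Applying \eqref{L4} to $f$, we find
\[
\sum_n|S_n|^{1/2}\le4\sum_n\|f\|^2_{L^4(\Omega_n\times J)}\le C\tau\,\Gamma^{-1/2}.
\]
The numbers $\Theta_n=\iint\rho\sech(x_2/g-n)$ satisfy $\sum_n\Theta_n\le C\tau$. By Proposition \ref{local} and two applications of H\"older's inequality,
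\[
\iint_S\rho\le C\sum_n\Theta_n^{1/3}|S_n|^{1/3}\le C\Big(\sum_n\Theta_n\Big)^{1/3}\Big(\sum_n|S_n|^{1/2}\Big)^{2/3}\le C\tau\,\Gamma^{-1/3}.\qedhere
\]
\end{proof}

\subsection{The torus}

On $\T^2$ the mass may cross the same layer many times, so the proof of Proposition \ref{local} is unavailable. Instead we measure the height of $\rho$ relative to $h$.

\begin{proof}[Proof of Proposition \ref{key} for $\Omega=\T^2$]
Let $R=\ell/B$, and take layers $\Omega_n$ of equal height in $[R,2R]$. Put
\[
a(x_2,t)=\int h^2(y,t)\,w_R(x_2-y_2)\,dy,\qquad Z=\iint|\nabla\psi|^2a,\qquad s_n(t)=\|h(t)\|_{L^2(\Omega_n^*)} .
\]
Since $s_n^2\le Ca$ on $\Omega_n^*$,
\begin{equation}\label{sZ}
\int_J\sum_ns_n^2\,\|\nabla\psi\|_{L^2(\Omega_n^*)}^2\,dt\le CZ .
\end{equation}

\noindent\textbf{Step 1: $Z\le C\tau$.}
Let $\Phi$ be a periodic primitive of $w_R-R/2$ with $|\Phi|\le CR$, and define
\[
P(t)=\int_{\T^2\times\T^2}\rho(x,t)\,h^2(y,t)\,\Phi(x_2-y_2)\,dx\,dy .
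\]
By \eqref{hest}, $|P|\le CR\tau$. We have
\[
\p_th^2=-\Delta h^2-\divv(bh^2)+2|\nabla h|^2-(\rho-\rho_M)h^2 .
\]
The two Laplacians cancel in $P'$, and we are left with
\begin{align*}
P'={}&\int_{\T^2\times\T^2}\rho(x)h^2(y)\,\Phi'(x_2-y_2)\,\big(b(x)-b(y)\big)\cdot e_2\\
&+\int_{\T^2\times\T^2}\rho(x)\big[2|\nabla h|^2-(\rho-\rho_M)h^2\big](y)\,\Phi(x_2-y_2).
\end{align*}
Integrate over $J$. The second line contributes at most $CR\tau$ in absolute value, and the terms with $b_0$ contribute at most $Cg\tau$. Dividing by $g\ge R$, we get
\[
-\int_J\int h^2(y)\int\rho(x)\,\p_1\psi(x)\Big(w_R(x_2-y_2)-\frac R2\Big)dx\,dy\,dt\le C\tau+C\iint h^2|\nabla\psi| .
\]
We apply \eqref{wd} for each $y$, and note that $|\int\rho\,\p_1\psi|\le\|\rho\|_{L^2}^2\le MB/\tau$. This shows that the left side is at least
\[
Z-\frac{C(1+RB)}\tau\iint h^2\ge Z-C\tau .
\]
On the other hand, \eqref{NL} gives $\int_{\Omega_n}h^2|\nabla\psi|\le Cs_n\|\nabla\psi\|_{L^2(\Omega_n)}\|\chi_nh\|_{H^1}$. By \eqref{sZ} and \eqref{hest}, $\iint h^2|\nabla\psi|\le C\sqrt{Z\tau}$. Therefore $Z\le C\tau$.

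\medskip\noindent\textbf{Step 2: the mass on $S$.}
Fix $t$ and $n$ with $s_n>0$. Let $\phi=\chi_nf$ and $r=s_n$, so that $\|\phi\|_{L^2}\le r\le2\pi$. Write
\[
\phi^2=\p_1\varphi+\frac1r\int_0^r\phi^2(x-\sigma e_1)\,d\sigma,\qquad
\varphi(x)=\int_0^r\Big(1-\frac\sigma r\Big)\phi^2(x-\sigma e_1)\,d\sigma .
\]
Both terms are supported in $\Omega_n^*$. As $0\le\phi\le1$, we have $\|\nabla\varphi\|_{L^2}\le r\|\nabla\phi\|_{L^2}$. The second term is bounded pointwise by
\[
\frac1r\sup_{x_2}\int_\T\phi^2\,dx_1\le\frac2r\|\phi\|_{L^2}\|\nabla\phi\|_{L^2}\le2\|\nabla\phi\|_{L^2}.
\]
Since $\int\rho\,\p_1\varphi=-\int\nabla\psi\cdot\nabla\varphi$, it follows that
\[
\int_{\Omega_n}\rho f^2\le\|\nabla(\chi_nf)\|_{L^2}\Big(s_n\|\nabla\psi\|_{L^2(\Omega_n^*)}+2\int_{\Omega_n^*}\rho\Big).
\]
Sum over $n$, integrate over $J$, and use \eqref{hest} and \eqref{sZ}:
\[
\iint_S\rho\le4\iint\rho f^2\le C\Big(\frac\tau\Gamma\Big)^{1/2}(Z+M^2\tau)^{1/2}\le C\tau\,\Gamma^{-1/2}.\qedhere
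\]
\end{proof}

\subsection{Loss of mass}

\begin{prop}\label{leak}
For $m_0\in(0,1]$ there are $\eta>0$, $\delta\in(0,1)$ and $\Gamma\ge1$, depending only on $m_0$, $M$ and $\Omega$, with the following property. If $J=[t_1-\tau,t_1]$ is $B$-admissible with $B\ge\Gamma$, and $m(1/\tau,t_1)\ge m_0$, then for some $t\in J$,
\[
m(\delta/\tau,t)\ge m(1/\tau,t_1)+\eta .
\]
\end{prop}
\begin{proof}
Fix $\kappa$ so small that $C\Gamma^{-1/3}\le m_0/2$ in Proposition \ref{key}. Let $\vartheta:[0,\infty)\to[0,1]$ be smooth, equal to $0$ on $[0,1/2]$ and to $1$ on $[1,\infty)$. Solve \eqref{adj} with $h(t_1)=\vartheta(\tau\rho(t_1))$. Then $\int h(t_1)\le2M\tau$, and throughout $J$,
\[
\int\rho h\ge m(1/\tau,t_1)\ge m_0 .
\]
By Proposition \ref{key}, there is $t\in J$ at which $\int_{\{h>1-\kappa\}}\rho\le m_0/2$. At this time
\[
\int\rho h(1-h)\ge\kappa\int_{\{h\le1-\kappa\}}\rho h\ge\frac{\kappa m_0}2 .
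\]
Since $0\le2h-h^2\le1$ and $\int h\le3M\tau$,
\[
m(\delta/\tau,t)\ge\int\Big(\rho-\frac\delta\tau\Big)(2h-h^2)\ge m(1/\tau,t_1)+\frac{\kappa m_0}2-6M\delta .
\]
It remains to take $\delta=\kappa m_0/(24M)$ and $\eta=\kappa m_0/4$.
\end{proof}

\section{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{main}]
Let $m_0=\min(1,(8C_0)^{-2})$, with $C_0$ from Lemma \ref{small}, and let $\eta,\delta,\Gamma$ be given by Proposition \ref{leak}. Fix an integer $k>M/\eta$ and set
\[
B=\max(\Gamma,24\delta^{-k}),\qquad K_0=\max\big(B^4,(k+1)B\big).
\]
These numbers depend only on $M$ and $\Omega$. Let $\omega(t)=\ell^{-2}+t^{-1}$. For $T<T_*$ the quantity
\[
K=\sup_{0<t\le T}\frac{\|\rho(t)\|_{L^\infty}}{\omega(t)}
\]
is finite. We claim that $K<K_0$.

Suppose not. Pick $t_*\le T$ with $\|\rho(t_*)\|_{L^\infty}\ge K\omega(t_*)/2$, and put $A=2K\omega(t_*)$. Then
\[
\|\rho(t_*)\|_{L^\infty}\ge\frac A4,\qquad\rho\le A\ \text{ during }[t_*/2,t_*],\qquad\frac1A\le\frac{\min(\ell^2,t_*)}{2K_0}.
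\]
Let $t_0=t_*-1/A$ and $\tau_j=24\delta^{-j}/A$ for $0\le j\le k$. Lemma \ref{small} with $\lambda=A/24$ gives $m(1/\tau_0,t_0)\ge m_0$. By the choice of $B$ and $K_0$,
\[
A\le\frac B{\tau_j},\qquad B^3\tau_j\le\ell^2,\qquad\frac1A+\sum_{j<k}\tau_j\le\frac{t_*}2 .
\]
In particular, every subinterval of $[t_*/2,t_*]$ of length $\tau_j$ is $B$-admissible. We may thus apply Proposition \ref{leak} $k$ times in succession. It produces times $t_{j+1}\in[t_j-\tau_j,t_j]$ with
\[
m(1/\tau_{j+1},t_{j+1})\ge m(1/\tau_j,t_j)+\eta,\qquad 0\le j<k .
\]
Then $m(1/\tau_k,t_k)>k\eta>M$, which exceeds the total mass. This proves the claim.

Consequently $\|\rho(t)\|_{L^\infty}\le K_0(1+g^{-2}+t^{-1})$ on $(0,T_*)$, and so $T_*=\infty$. If $\Omega=\R^2$, the function $g^2\rho(gx,g^2t)$ has the same mass and solves \eqref{sys} with coupling $1$. Applying \eqref{bound} to it gives $\|\rho(t)\|_{L^\infty}\le C(g^{-2}+t^{-1})$.
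\end{proof}

\section{Sharpness of the bound}

\begin{proof}[Proof of Theorem \ref{sharp}]
Choose coordinates with $\D(0,4r)\subset\Omega$. Let $\phi$ be smooth, radial and nondecreasing, equal to $|x|^2$ in $\D(0,r)$ and constant outside $\D(0,2r)$. For a solution of mass $M$ put $V(t)=\int\rho\phi$. We have $|\nabla\phi|^2\le C\phi$, and the mass outside $\D(0,r)$ is at most $V/r^2\le C\sqrt V$. For $x\in\D(0,2r)$,
\[
\nabla c(x)=-\frac1{2\pi}\int_{\D(0,3r)}\frac{x-y}{|x-y|^2}\,\rho(y)\,dy+O(1).
\]
The quotient $(\nabla\phi(x)-\nabla\phi(y))\cdot(x-y)/|x-y|^2$ is bounded, and equals $2$ for $x,y\in\D(0,r)$. Symmetrization therefore gives
\[
\int\rho\Delta\phi+\int\rho\nabla c\cdot\nabla\phi\le-2\gamma+C\sqrt V,\qquad2\gamma:=\frac{M^2}{2\pi}-4M>0 .
\]
Also $\|u\|_{L^2}\le g\|\rho\|_{L^2}$, so $|\int\rho u\cdot\nabla\phi|\le Cg\|\rho\|_{L^\infty}\sqrt V$. Altogether,
\begin{equation}\label{vir}
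V'\le-2\gamma+C\big(1+g\|\rho\|_{L^\infty}\big)\sqrt V .
\end{equation}

Fix $K\ge1$ and a nonnegative $\rho_*\in C_c^\infty(\D(0,1))$ of mass $M$. Let $\rho_0=\sigma^{-2}\rho_*(x/\sigma)$ with $\sigma=C_1Kg$, where $C_1=C_1(M,\Omega)$ is large and $g$ is small. Then $V(0)\le M\sigma^2$. Put $T=M\sigma^2/\gamma$, and suppose that $t\|\rho(t)\|_{L^\infty}\le K$ on $(0,T]$.

By the maximum principle, $\|\rho(t)\|_{L^\infty}\le2\|\rho_0\|_{L^\infty}$ for $t\le1/(2\|\rho_0\|_{L^\infty})$. Hence $\|\rho\|_{L^\infty}\le CK\sigma^{-2}$ on all of $[0,T]$. As long as $V\le2M\sigma^2$, the inequality \eqref{vir} gives
\[
V'\le-2\gamma+C\sigma+C/C_1\le-\gamma .
\]
This forces $V(T)\le0$, which is impossible. So, for every sufficiently small $g$, there are a solution of mass $M$ and a time $t\le CK^2g^2\le 1$ with $\|\rho(t)\|_{L^\infty}>K/t$.

Now assume that $\|\rho(t)\|_{L^\infty}\le C_2(1+\beta(g)+t^{-1})$ for all data of mass $M$, with $C_2\ge1$. Taking $K=3C_2$, we obtain $\beta(g)\ge1/t\ge(CK^2g^2)^{-1}$.
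\end{proof}

\end{document}
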